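# Optimal partitions of the grid into no-(k+1)-in-line sets, and exact bounds in every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Results

A *$t$-flat* is a $t$-dimensional affine subspace. Call $S\subseteq[n]^d$ *$(k,t)$-admissible* if every $t$-flat contains at most $k$ of its points. Let $f_{k,d,t}(n)$ be the largest size of such a set, and let $\chi_{k,d,t}(n)$ be the least number of such sets that partition $[n]^d$. Axis-parallel flats give
$$f_{k,d,t}(n)\le kn^{d-t},\qquad \chi_{k,d,t}(n)\ge\lceil n^t/k\rceil .$$

**Previous results.** Kovács, Nagy and Szabó [KNS] proved $f_{k,2,1}(n)=kn$ for $C\sqrt{n\log n}\le k\le n$. Grebennikov and Kwan [GK] proved this for $10^{37}\le k\le n$. The best results so far are due to Ghosal, Goenka, Grebennikov, Keevash, Kwan and Pham [G+]:

- $f_{k,2,1}(n)=kn$ for $3\le k\le n$ and $n\ge n_0$;
- $f_{k,d,t}(n)=(1-o(1))kn^{d-t}$ for $d+1\le k\le n^t$.

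Section 6 of [GK] raises two further problems. One is whether the planar grid can be partitioned into extremal sets when $k$ is large and divides $n$. The other is whether the higher-dimensional bound is exact, which is also left open in [G+]. We answer both for all large $n$.

**Theorem 1.** *Let $1\le t<d$. There are constants $n_0$ and $\kappa=\kappa(d,t)$, with*
$$\kappa(d,1)=d+1,$$
*such that for all $n\ge n_0$ and $\kappa\le k\le n^t$,*
$$f_{k,d,t}(n)=kn^{d-t}\qquad\text{and}\qquad \chi_{k,d,t}(n)=\lceil n^t/k\rceil .$$
*Moreover, some optimal partition has $\lfloor n^t/k\rfloor$ parts of size exactly $kn^{d-t}$.*

In the plane, for every $k\ge3$, this replaces the single extremal set of [GK] and [G+] by $\lfloor n/k\rfloor$ disjoint ones, with an admissible remainder. For lines in any dimension, it makes the asymptotic theorem of [G+] exact in its whole range.

For $t\ge2$ our $\kappa$ is much larger than $d+1$. We do not compute $n_0$, and we prove nothing about $k=2$; see [P] for recent progress there.

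The *height* of a rational flat is the covolume of the lattice of integer vectors parallel to it. A flat is *rainbow* if its grid points have distinct colours.

**Theorem 2.** *There is $\kappa=\kappa(d,t)$, with $\kappa(d,1)=d+1$, such that the following holds for all fixed $K,H$ and all large $n$. Partition $[n^t]$ into intervals of length at most $K$, called blocks. Then there is a colouring $[n]^d\to[n^t]$ in which*

1. *every $t$-flat of height at most $H$ is rainbow;*
2. *every non-rainbow $t$-flat has at most $\kappa$ points with colours in any one block.*

*Proof of Theorem 1.* Cut $[n^t]$ into intervals of length $k$ and at most one shorter interval. Cut each interval of length at least $\kappa$ into blocks with lengths in $[\kappa,2\kappa)$. An interval shorter than $\kappa$ is a single block. Apply Theorem 2 with $K=2\kappa$ and $H=1$.

Each interval has at most $k$ colours and at most $k/\kappa$ blocks, so its preimage is $(k,t)$-admissible. Each axis-parallel $t$-flat meeting the grid sees every colour exactly once, which gives the stated sizes. ∎

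Theorem 2 also shows that the queen graph on $[n]^d$ has chromatic number $n$ for all large $n$.

**Method and credit.** We follow the scheme of reserve, absorber, regularity boost, nibble and cover used by Delcourt and Postle [DP] and Keevash [K]. The splitting and exchange operations are adapted from [K]. Boosting comes from [GKLO], and octahedral decompositions go back to Graver–Jurkat and Wilson. The division into heavy and light flats is from [GK] and [G+]. Martingale weights are a standard nibble device and are used for collinearity constraints in [P].

Three further ingredients are needed. Long diagonals have no spare capacity, so we treat them as a nested family of design problems (§2). We construct a sparse family of integral solutions for these problems (§4). Finally, we run a nibble that handles polynomially many directions at once (§6).

**Conventions.** Put
$$D=d+t,\qquad Q=n^t,\qquad \theta=\frac1{30d},\qquad M=n^{\theta/(8d)}.$$
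Choose $\varepsilon>0$ small in terms of $D$, and enlarge $H$ in terms of $D$ and $K$. Then choose $c>0$ small, $\beta>0$ much smaller, and $n$ large. The notation $\tilde O$ hides powers of $\log n$, and $\Omega(1)$ denotes a positive constant. "Whp" means with failure probability at most $n^{-A}$, for a constant $A$ as large as needed. All union bounds are over polynomially many events.

The *compensator* of a process is the sum of its conditional expected increments, or the corresponding integral in continuous time. The *intensity* of an event is the compensator of the number of steps at which it occurs. If an increasing process $N$ starts at $0$, has jumps at most $b$, and has compensator $\Lambda$, then whp, at all times,
$$N\le 2\Lambda+O(b\log n).\tag{1}$$
Indeed, $\exp((N-2\Lambda)/b)$ is a supermartingale. Similarly, for a counting process and $0<\mu\le1$, the supermartingale $\mu^{-N}e^{-\Lambda/\mu}$ gives
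$$\mathbb P(N\text{ reaches }j\text{ while }\Lambda\le\mu)\le e\mu^j.\tag{2}$$
We also use the standard inequalities of Chernoff, McDiarmid and Freedman.

## 2. The constraints

Identify the colours with $[n]^t$ along a Hamilton path of that grid, so each block has diameter at most $K$. We construct the graph of the colouring inside $[n]^D$, which we identify with $\mathbb Z_n^D$. From now on, *points* are elements of this set.

### Exact flats and sheets

Let $\|a\|$ be the distance from $a$ to $n\mathbb Z$. For a point $p$, define a multigraph $G_p$ on $\{0,1,\dots,D\}$ as follows.

- Join distinct $i,j\ge1$ by an edge of sign $\sigma\in\{\pm1\}$ if $\|p_i-\sigma p_j\|\le\varepsilon n$.
- Join $i$ to $0$ if $\|2p_i\|\le D\varepsilon n$.

The *level* of $p$ is the number of components not containing $0$.

A *move* at $p$ is a nonzero $v\in\{0,\pm1\}^D$ whose support is connected by edges $ij$ of sign $v_iv_j$. A cycle with negative sign product forces its vertices to be joined to $0$. Hence each component not containing $0$ is the support of a unique move, up to sign.

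Let $v_1,\dots,v_j$ be moves at $p$ with disjoint supports. They are moves at every point of the coset $p+\langle v_1,\dots,v_j\rangle$. Partition $\{0,\dots,D\}$ into their supports and the components induced on the remaining indices, and call this partition $\mathcal P$. At every point of the coset, the components are unions of parts of $\mathcal P$. They equal the parts of $\mathcal P$ at all but an $O_D(\varepsilon)$ fraction of the points.

When $j=t$, we call the coset an *exact flat*, of level $|\mathcal P|-1\in[t,D]$. Thus an exact flat of level $r$ has $Q$ points. All have level at most $r$, and all but $O_D(\varepsilon Q)$ have level $r$. **Our final set will contain exactly one point of every exact flat.**

If $p$ has level $r\ge t$, its *sheet* is $p+\langle v_1,\dots,v_r\rangle\cong\mathbb Z_n^r$, where the $v_i$ are the moves on its $r$ components. Every level-$r$ point of this coset has the same components and the same sheet.

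An exact flat through $p$ has level $r$ precisely when its partition $\mathcal P$ is the component partition of $G_p$, that is, when it is spanned by $t$ of the $v_i$. So every exact flat of level $r$ is a coordinate $t$-flat of exactly one sheet of level $r$. All coordinate $t$-flats of that sheet are exact flats of level at most $r$.

Within a sheet, put $s=r-t$ and use the following terms.

- A *vertex in part $i$* is a value of the $i$th sheet coordinate.
- A *tuple* is a set of vertices in distinct parts. Points are $r$-tuples.
- A *face* is an $s$-tuple. We identify it with the exact flat of points extending it.
- A vertex is *good* if its support has no edge to the part of $\mathcal P$ containing $0$.
- Two vertices in different parts are *compatible* if there is no edge between their supports.
- A *clique* is a tuple of good, pairwise compatible vertices.

A point or face has level $r$ exactly when it is a clique. Since $\varepsilon$ is small, we have:

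**(E)** Given $O_D(1)$ good vertices, choose $O_D(1)$ further vertices independently and uniformly in prescribed parts. With probability at least $0.9$, each new vertex is good, differs from all the others, and is compatible with all those in other parts.

### Tracks

We use two known facts. There are $O(h^d)$ rational $t$-dimensional linear subspaces of $\mathbb R^d$ of height at most $h$ [S]. A $t$-flat of height $h$ that is affinely spanned by points of $[n]^d$ contains at most $C_dQ/h$ of them [GK, proof of Proposition 2.5].

Our constraints are the following *tracks*. Here $L$ is a $t$-flat of $\mathbb R^d$, $z$ is a colour and $Z$ is a block.

- **Exact flats** have capacity $1$ and weight $u=1$.
- **Heavy tracks** are the sets $(L\cap[n]^d)\times\{z\}$, with $L$ of height at most $H$, that lie in no exact flat. They have capacity $1$ and weight $u=1$.
- **Light tracks** are the sets $(L\cap[n]^d)\times Z$, with $L$ spanned by grid points and of height $h>H$. They have capacity $d+1$ and weight $u=2C_dK/h$. Thus $2|F|/Q\le u(F)\le1/10$.
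- **Knots**, defined below, have capacity $1$.

A track of the first three kinds is *long* if $u\ge n^{-\theta}$, and *short* otherwise. **If $t\ge2$, we remove the short sets from the list of tracks.** They are handled in §7. The knots are the sets $\{x\}\times Z$ and the intersections of two distinct long light tracks.

The tracks have the following properties.

**(T1)** A point lies in $O(1)$ exact flats and heavy tracks, and in $O(a^{-d})$ light tracks of weight at least $a$. Hence it lies in $O(n^{1/30})$ long tracks and $O(n^{1/15})$ knots.

**(T2)** Two points that share no knot lie in at most one common light track.

**(T3)** Knots have size $O(Q/n)$. A long track meets any other track in $O(Q/n)$ points.

**(T4)** A heavy track has at most $(1-\varepsilon/2)Q$ points.

The first two are immediate. For (T3), every track other than a knot has a *direction*, a $t$-dimensional subspace of $\mathbb R^D$, and is covered by $O(1)$ translates of it. Flats of different directions share $O(Q/n)$ points. Also, **distinct tracks of the same direction are disjoint**. Indeed, a heavy track meeting an exact flat of the same direction would be contained in it, and no light direction is exact because $H$ is large. The other cases are clear.

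For (T4), suppose $L$ has more than $(1-\varepsilon/2)Q$ grid points. Parametrise it by $t$ coordinates $y_1,\dots,y_t$. Each other coordinate is an affine function of $y$. Its coefficients are integers, since the projected grid points include adjacent pairs in every coordinate direction.

A coefficient of absolute value at least $2$ would bound their density by $1/2+o(1)$. Two nonzero coefficients would bound it by $3/4+o(1)$. So each coordinate is constant or has the form $\pm y_i+b$, and the density forces $\|b\|\le\varepsilon n$. Hence $(L\cap[n]^d)\times\{z\}$ lies in an exact flat, proving (T4).

## 3. Placing points

We shall *place* points in random batches of size $O_D(1)$. The final set will be a subset of the placed points.

For a non-exact track $F$, let $m_F$ be its capacity minus its number of placed points. A point is *blocked* if it lies in a non-exact track with $m_F=0$. It is *tied* if it lies in a knot with $m_F=0$. A track is *critical* if it is long or has $m_F\le1$.

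Every batch will be *legal*: its points are unblocked, no two lie in a common critical non-exact track, and no three lie in a common light track. Consequently, no non-exact track ever exceeds its capacity.

We maintain the following bounds on the intensities of placement.

**(H)** Each long light track $F$ is hit with intensity at most $5u(F)$. Each point has intensity at most $M/Q$. If $t=1$, each pair of points occurs in a common batch with intensity at most $M^2/Q^2$.

**Lemma 3.** *Whp the following hold as long as (H) holds.*

*(a) Every untied point $p$ satisfies*
$$\phi(p):=\sum_{\substack{F\ni p\\ \text{long light}}}u(F)^{\max(m_F,1)}\le(\log n)^{1-1/(d+2)},\qquad
\psi(p):=\sum_{\substack{F\ni p\\ \text{short}}}u(F)^{\max(m_F-1,0)}\le n^{\theta/2}.\tag{3}$$
*In particular, $p$ lies in at most $n^{\theta/2}$ critical short tracks, and in $O(n^{1/15})$ critical tracks altogether.*

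*(b) Consider a period in which every long non-exact track $F$ receives intensity at most $n^{-\Omega(1)}u(F)$. Let $B$ be a subset of an exact flat, fixed at the start of the period, with $|B|\ge Qn^{-1/2}$. Then only $o(|B|)$ points of $B$ become blocked during the period.*

*Proof.* (a) Fix $p$ and a dyadic number $a$, and treat long and short tracks separately. Let $N_j$ count the light tracks through $p$, of weight in $(a/2,a]$, that contain at least $j$ placed points sharing no knot with $p$. We have $N_0=O(a^{-d})$. By (T2), each $N_j$ has jumps $O(1)$.

For short tracks, the compensator of $N_j$ is $O(MaN_{j-1}+M^2a^2N_{j-2})$, where $N_{-1}=0$. For long tracks it is $O(aN_{j-1})$. By (1) and induction,
$$N_j=O\big(M^j(a^{j-d}+\log n)\big)\qquad(0\le j\le d),$$
and the factor $M^j$ can be omitted for long tracks.

If $p$ is untied, no placed point shares a knot with it. Therefore
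$$\psi(p)\le\sum_a\sum_{j\le d}N_ja^{d-j}=O(M^d\log^2n)$$
and
$$\phi(p)\le\sum_a\sum_{j\le d}N_ja^{d+1-j}=\sum_aO\big(\min(a^{-d},a\log n)\big)=O\big((\log n)^{d/(d+1)}\big).$$

(b) Fix an initially unblocked $p\in B$. Evaluate the $m_F$ just before the latest step at whose start $p$ was unblocked. Up to and including that step, a batch can fill a track through $p$ only if this value is $1$, or if the track is short and this value is $2$. So the intensity of blocking $p$ is at most
$$n^{-\Omega(1)}(1+\phi(p))+O(Mn^{1/15-1})+M^2n^{-\theta}\psi(p)\le n^{-\Omega(1)}.$$
The three terms account for long tracks, knots and short tracks.

By (a) and (T2), a batch fills $O(n^{1/15})$ tracks. By (T3), it blocks $O(Qn^{1/15-1})$ points of $B$. Now apply (1). ∎

## 4. Integral solutions in a sheet

Fix a sheet $\mathbb Z_n^r$. For a real function $f$ on it, let $\partial f$ record the sum of $f$ over each face.

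For $I\subseteq[r]$, an *$I$-array* is an integer function on $\mathbb Z_n^I$, also viewed as a formal sum of tuples. Its *marginal* on $J\subseteq I$ is obtained by summing out the other coordinates. It is *null* if all its proper marginals vanish. An *octahedron* is an array $\bigotimes_{i\in I}(a_i-b_i)$, where $a_i,b_i$ are vertices. For $I=\emptyset$ it is the number $1$.

A list of arrays *generates* $z$ if $z$ is a combination of its members with coefficients $0,\pm1$. Repetitions in the list are allowed. Its *load* is the array counting occurrences of each tuple, ignoring signs.

A nonnegative array is *thin* if its entries are $\tilde O(1)$ and its sums along coordinate lines are at most $n^{1-\Omega(1)}$. A list of points or faces is *thin* if each face belongs to $\tilde O(1)$ members and each $(s-1)$-tuple belongs to at most $n^{1-\Omega(1)}$ members. All constants below are uniform over sheets.

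**Lemma 4.** *For $V\subseteq\mathbb Z_n$ and an integer $B\ge1$, some list of octahedra in $V^j$, with load $\tilde O(B)$, generates all null arrays $z$ on $V^j$ with $\|z\|_\infty\le B$.*

*Proof.* We may assume that $V$ is a cube $\{0,1\}^a$. Otherwise, embed it in a cube less than twice as large, and afterwards apply an at most two-to-one retraction onto $V$.

Let $\delta$ send each oriented edge of the cube to the difference of its endpoints. We seek a small integer solution of $\delta^{\otimes j}x=z$. Some integer solution exists, because
$$z=\sum_y z(y)\bigotimes_i(y_i-o)$$
for any fixed vertex $o$, and each $y_i-o$ is the image of a path.

Let $A_i$ average over the first $i$ bits. A zero-sum vector $g$ on $V$ equals $\sum_i(A_{i-1}g-A_ig)$. The $i$th term is the image of a combination of edges in direction $i$, with coefficients at most $\|g\|_\infty$ in absolute value. This defines a linear map of $\ell_\infty$ operator norm at most $1$ that is a right inverse of $\delta$ on zero-sum vectors. Its $j$th tensor power gives a real solution bounded by $B$.

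The two solutions differ by an element of $\ker\delta^{\otimes j}$. This kernel is spanned by tensors of one $4$-cycle and $j-1$ edges. Each coordinate occurs in at most $ja$ such tensors. Rounding their coefficients gives an integer solution bounded by $B+ja$.

Take $B+ja$ copies of every octahedron formed from cube edges. The load is at most $(B+ja)a^j$. ∎

**Lemma 5.** *Let $Y$ be a thin array on $\mathbb Z_n^j$. There is a random list of octahedra that always has thin load $\ell$ and generates all null $z$ with $|z|\le Y$. Moreover, $\mathbb P(\ell(e)>0)\le n^{-\Omega(1)}$ whenever $Y(e)=0$.*

*Proof.* We use induction on $j$. The case $j=0$ is trivial. Suppose the line sums of $Y$ are at most $n^{1-\alpha}$. Choose a uniformly random $V\subseteq\mathbb Z_n$ of size $\lceil n^{1-b}\rceil$, where $b>0$ is a sufficiently small constant. We move the coordinates into $V$ one at a time. Starting with $Y_0=Y$, we maintain a thin bound $Y_i$ on the remaining array, with line sums at most $n^{1-\alpha/2}$.

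At step $i$, slice $Y_{i-1}$ according to the value $v$ of coordinate $i$. Apply induction independently to the slices, obtaining lists $\mathcal O_v$. Their loads are the slices of an array $\ell_i$.

Whp $\ell_i$ is thin. Within slices this is the induction hypothesis. On a line in direction $i$, at most $n^{1-\alpha/2}$ entries of $Y_{i-1}$ are nonzero. At the other positions, $\ell_i$ is nonzero independently with probability at most $n^{-\Omega(1)}$, so Chernoff's inequality applies. These exponents do not depend on $b$.

Now choose a uniformly random map $\pi:\mathbb Z_n\to V$, and let $\pi_*$ push arrays forward in coordinate $i$. For small $b$, all entries of $\pi_*Y_{i-1}$ and $\pi_*\ell_i$ have mean at most $1$, so whp they are $\tilde O(1)$. Whp all fibres of $\pi$ have size at most $2n^b$, so line sums grow by at most this factor. Thus both arrays are thin, and $Y_i=\pi_*Y_{i-1}$ satisfies the required bound.

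If $z$ is null and $|z|\le Y_{i-1}$, then its slices $z_v$ are null, and
$$z-\pi_*z=\sum_v(v-\pi(v))\otimes z_v .$$
Add the octahedra $(v-\pi(v))\otimes O$, for $O\in\mathcal O_v$, to our list. Their load is at most $\ell_i+\pi_*\ell_i$. The remaining array $\pi_*z$ is null and bounded by $Y_i$.

After $j$ steps, apply Lemma 4 on $V^j$ with $B=\tilde O(1)$. This adds a thin load.

Finally, suppose $Y(e)=0$. With probability $1-O(n^{-b})$, no coordinate of $e$ is in $V$. Then every $Y_i$, every $\pi_*\ell_i$ and the final load vanish at $e$. By induction, each $\ell_i(e)$ is nonzero with probability at most $n^{-\Omega(1)}$. Conditioning on all the whp events at most doubles these probabilities. ∎

The next lemma replaces arbitrary tuples by cliques.

**Lemma 6.** *Fix $I\subseteq[r]$. There is a linear map $\Psi$ on $J$-arrays, for all $J\subseteq I$, with these properties.*

- *It commutes with marginals and fixes cliques.*
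- *It sends each tuple to a signed sum of $O_D(1)$ cliques.*
- *Each tuple occurs $\tilde O(1)$ times in all these sums together.*

*It can also be chosen to send a given list of $I$-arrays with thin load to a list with thin load.*

*Proof.* Define $\Psi$ by increasing $|J|$. For a non-clique $\sigma$ of type $J$, independently choose a uniformly random clique $y$ of type $J$ compatible with all vertices occurring in $\Psi(\sigma_A)$, $A\subsetneq J$. By (E), at least half of all tuples qualify. Put
$$\Psi(\sigma)=-\sum_{A\subsetneq J}(-1)^{|J\setminus A|}\,\Psi(\sigma_A)\otimes y_{J\setminus A}.$$
When coordinate $i$ is summed out, the terms cancel in pairs except for $\Psi(\sigma_{J\setminus\{i\}})$. So $\Psi$ commutes with marginals.

Fix a tuple $e$ and a set $A$. By induction, $e_A$ occurs $\tilde O(1)$ times among the sums $\Psi(\sigma_A)$. Each $\sigma_A$ has $n^{|J\setminus A|}$ extensions, and for each the probability that $y_{J\setminus A}=e_{J\setminus A}$ is $O(n^{-|J\setminus A|})$. The expected number of occurrences of $e$ is thus $\tilde O(1)$, and (1) applies.

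For a given thin load, the extensions of $\sigma_A$ have total load at most $n^{|I\setminus A|-\Omega(1)}$. Hence non-cliques contribute expected load at most $n^{-\Omega(1)}$ to each entry. Apply (1) to the entries and line sums. ∎

**Lemma 7.** *Let $X$ be a thin set of level-$r$ faces. There is a thin list $\mathcal C$ of level-$r$ points with the following property. If $f$ is real and $\partial f$ is $\{0,1\}$-valued and supported on $X$, then $\partial f=\partial\Phi$ for some $\Phi$ generated by $\mathcal C$.*

*Proof.* For $j=0,\dots,s$, we enlarge $\mathcal C$ so that, for every such $f$, the marginals of $f-\Phi$ on sets of size at most $j$ can be made zero.

Suppose this has been done for sizes below $j$. The residual $\partial(f-\Phi)$ is integral and supported on cliques. Its absolute value is bounded by thin arrays that do not depend on $f$.

For $|I|=j$, the marginal $z_I$ of $f-\Phi$ is therefore a null integer array supported on cliques. If $j<s$, its entries are at most $n^{s-j-\Omega(1)}$ in absolute value, and we apply Lemma 4. If $j=s$, we apply Lemma 5. In both cases we obtain a list $\mathcal O$ that generates every possible $z_I$.

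Apply Lemma 6. Since $\Psi z_I=z_I$, the null arrays $\Psi(O)$, for $O\in\mathcal O$, also generate $z_I$. Their load has $A$-marginals at most $n^{s-|A|-\Omega(1)}$ whenever $A\subseteq I$ and $|A|<s$. If $j=s$, its entries are $\tilde O(1)$.

For each $O$, independently choose a uniformly random clique $y$ of type $[r]\setminus I$ compatible with all vertices of $\Psi(O)$. Add the points occurring in $\Psi(O)\otimes y$ to $\mathcal C$, with multiplicity. This array has $I$-marginal $\Psi(O)$, and zero marginal on every set not containing $I$. So it allows us to cancel $z_I$ without affecting any other marginal of size at most $j$.

It remains to check thinness. Let $|J|\in\{s-1,s\}$. If $J\subseteq I$, the preceding load bounds suffice. Otherwise, the expected number of new points containing a given $J$-tuple is at most
$$n^{s-|I\cap J|-\Omega(1)}\cdot O(n^{-|J\setminus I|})\le n^{s-|J|-\Omega(1)},$$
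and (1) applies. ∎

## 5. The absorber

Call a family $X$ of exact flats *$\rho$-sparse* if every long track $F$ satisfies
$$\sum_{E\in X,\ E\ne F}|E\cap F|\le\rho\,u(F)Q.$$
Call it *sparse* if this holds with $\rho=n^{-\Omega(1)}$.

The faces of a sheet that belong to a sparse family form a thin set. Indeed, the faces extending a given $(s-1)$-tuple in one part each meet a fixed extension in another part in $Q/n$ points.

*Reserve* each exact flat independently with probability $n^{-\beta}$. For an exact flat $E$, let $B_E$ consist of the points of $E$ all of whose other exact flats are reserved. Whp the reserve is sparse, by (1) and (T3). Whp also
$$|B_E|\ge2n^{-c/4}Q\quad\text{for every }E.\tag{4}$$
This follows from McDiarmid's inequality: the mean is at least $n^{-O(\beta)}Q$, and $\sum_{E'\ne E}|E'\cap E|^2=O(Q^2/n)$.

**Proposition 8.** *There is a random procedure that whp places legal batches and marks a sparse family of exact flats, including the reserve, with the following properties.*

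**(A1)** *Some set $T$ has exactly one point on each marked flat and none on any unmarked exact flat.*

**(A2)** *Each exact flat has $o(Q)$ blocked points. Each $B_E$ has at least $n^{-c/4}Q$ unblocked points.*

**(A3)** *Each point receives intensity $\tilde O(1/Q)$, and each long light track receives $o(u(F))$. For $t=1$, each pair receives $\tilde O(1/Q^2)$.*

**(A4)** *Suppose $S$ has exactly one point on each unmarked exact flat, at most one on each reserved flat, and none on other marked flats. Then adding some of the placed points to $S$ gives exactly one point on every exact flat.*

### Gadgets

Work in a sheet. A *gadget* is a family of signed points. Its vertices consist of prescribed *root* cliques and $O_D(1)$ *free* vertices. A face of one of its points is *fresh* if it contains a free vertex. Otherwise it is a *root face*.

Fix a prime $q\in[D,2D]$ and distinct $a_1,\dots,a_r\in\mathbb F_q$. A *box* has a copy of $\mathbb F_q$ in each part. A polynomial $P$ represents the point $(P(a_i))_i$. Let $\mathcal P_0$ be the polynomials of degree less than $s$, including zero, and let $\mathcal P_1$ be the monic polynomials of degree $s$. By interpolation, each family covers every face of the box exactly once.

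We use three gadgets.

- An **extension** of a face is one point, formed by adding $t$ free vertices.
- A **split** of $\pm x$ uses a box in which $x$ is the zero polynomial and all other vertices are free. Its signed points are $\pm\big(\sum\mathcal P_1-\sum(\mathcal P_0\setminus\{0\})\big)$.
- An **exchange** for $y-y'$, where $y,y'$ share a specified face $e$, uses a chain $y=y_0,y_1,y_2,y_3=y'$. The points $y_1,y_2$ extend $e$ by disjoint sets of free vertices. For $i=1,2,3$, take a box in which $y_{i-1}$ is zero and $y_i$ is the member of $\mathcal P_1$ containing $e$. All its other vertices are new and free. The gadget is the sum over the three boxes of $\sum(\mathcal P_1\setminus\{y_i\})-\sum(\mathcal P_0\setminus\{y_{i-1}\})$.

A split has the same image under $\partial$ as $\pm x$, and an exchange has the same image as $y-y'$. We also have the following properties.

**(G1)** Each gadget point has at most $s$ root vertices, all in one root clique. So it has at least $t$ free vertices.

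**(G2)** For any two points of a gadget, there are $t$ parts that each contain a free vertex belonging to exactly one of them.

**(G3)** In a split or exchange, each fresh face belongs to exactly one positive and one negative point. In a split, each face of $x$ belongs to exactly one point, which has the sign of the split; call these points *near*. In an exchange, $e$ belongs to no point. Each other face of $y$ belongs to just one point, which is positive. Each other face of $y'$ belongs to just one point, which is negative.

Properties (G1) and (G3) follow from interpolation. For (G2), two points of one box differ in at least $t$ parts, and a box has at most one root vertex per part. A point of the middle box has at least $t$ free vertices outside the first box, and at least $t$ outside the third. The first and third boxes share no free vertices. These observations cover all cases.

### Construction

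Initially just the reserved flats are marked, and $T=\emptyset$. For $r=t,\dots,D$, perform the following five rounds. Each round runs through all sheets of level $r$.

- **Round 0.** Extend each currently marked level-$r$ face that has no point of $T$, and add the resulting points to $T$. Afterwards, let $X$ be the set of marked level-$r$ faces of the sheet, and obtain $\mathcal C$ from Lemma 7.
- **Round 1.** For each member $x$ of $\mathcal C$, create a split of $+x$ and a split of $-x$.
- **Round 2.** Extend every fresh face of every negative near point. Call the resulting points *anchors*, and regard them as negative.
- **Round 3.** For each positive near point $y$ and negative near point $y'$ with the same root face, create an exchange for $y-y'$. Call its negative points on root faces *temporary*.
- **Round 4.** For each temporary point $y$, create an exchange for $b-y$, where $b$ is the anchor on its root face.

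We place all gadget points except the near points whose root face is outside $X$. For each gadget in turn, choose its free vertices uniformly subject to three conditions.

1. They satisfy the conclusion of (E) with respect to the roots.
2. All fresh faces are unmarked.
3. The points to be placed form a legal batch. Every exact flat of level greater than $r$ through one of them is unmarked and contains only one of them.

Then mark the fresh faces and these higher-level flats. In particular, all exact flats through placed points are marked.

### The construction succeeds

We show inductively that the marked family stays sparse, that (3) holds, and that each exact flat has $o(Q)$ blocked points. Stop if one of these bounds, as derived below, fails.

**The roots in each round form a thin list.** In rounds 0 and 2 they are distinct marked faces. In round 1 this is Lemma 7.

For the other rounds, note that a face is fresh in at most one earlier gadget and is a root face in $\tilde O(1)$ of them. So it belongs to $\tilde O(1)$ earlier gadget points. Every $(s-1)$-tuple of such a point extends to a fresh face of that point, and this face is marked. Hence the earlier gadget points form a thin list. Each is used as a root $\tilde O(1)$ times.

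**An unrestricted uniform choice satisfies conditions 1–3 with probability at least $1/2$.** Condition 1 is (E). Condition 2 fails with probability $o(1)$, since the marked faces are thin.

By (G1), after conditioning on all but $t$ free vertices, a given gadget point is uniform on a face of the sheet. With probability $1-o(1)$, it is therefore unblocked and lies on no marked flat of higher level.

Now take two gadget points. By (G2), after suitable conditioning, their difference modulo $n$ is uniform on a coset of a subgroup $W$ generated by $t$ sheet moves. The only track through either point with the direction of $W$ is a face of the sheet.

For any other direction $U$, differences within tracks of direction $U$ lie in $O(1)$ fixed translates of $U$. Here we use that blocks have bounded diameter. So the probability that the two points share such a track is $O(1/n)$. There are $O(n^{1/30})$ long directions. Sharing a knot $\{x\}\times Z$ also has probability $O(1/n)$, and all other knots lie in long light tracks. This proves condition 3 for $t\ge2$.

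For $t=1$, we must also consider short tracks. Given two gadget points, one has a free vertex not in the other. Condition on all other vertices. If the fixed point is unblocked, it lies in at most $n^{\theta/2}$ critical short tracks. The moving point hits one of them with probability $O(n^{\theta/2-1})$.

Given three gadget points, vary a free vertex that belongs to one or two of them. One of their differences is fixed as an integer vector. Unless the corresponding two points share a knot, this determines the direction of any light track containing all three. Another difference is uniform along a sheet move, so the probability of such a track is $O(1/n)$. This completes the check of condition 3.

**Intensities.** The conditional probabilities are therefore at most twice the unrestricted ones. For $j<s$, a given $j$-tuple belongs to at most $n^{s-j-\Omega(1)}$ roots. By (G1), the intensity of a point $p$ in one round is at most
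$$\frac{n^{-\Omega(1)}}Q+\frac{\tilde O(1)}Q\,\#\{\text{level-}r\text{ flats through }p\text{ marked before the round}\}.\tag{5}$$
The second term covers points with $s$ root vertices, which are placed only on previously marked root faces. For $t=1$, (G2) gives an additional factor $O(1/n)$ for pairs.

By sparseness and (5), each long track $F$ that is not a level-$r$ exact flat receives intensity at most $n^{-\Omega(1)}u(F)$. The same count of roots shows that each level-$r$ face becomes fresh with intensity at most $n^{-\Omega(1)}$.

Thus every exact flat is newly marked with intensity at most $n^{-\Omega(1)}$. The sum in the definition of sparseness has jumps $O(Q/n)$, so (1) shows that the newly marked family is whp sparse.

These estimates give (A3), and hence (H). Lemma 3 now gives (3). Applied to the exact flats and the sets $B_E$, it also gives (A2). There are only $O(1)$ rounds, so whp the construction never stops early.

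### The absorbing property

In a sheet, let $N$ consist of the negative points from rounds 1–4 that are neither near nor temporary. We claim that

> $N$ covers each fresh face of rounds 1–4 exactly once, and covers no other face of the sheet.

Each such face has exactly one negative point in its own gadget. That point is in $N$ unless it is near or temporary. The points of $N$ on root faces make up exactly for these exceptions. There is one anchor on each fresh face of a negative near point, and one negative round-4 point on each fresh face of a temporary point. This proves the claim.

Add these sets $N$ to $T$ before passing to the next level. Round 0 and the claim give (A1).

Next, suppose $z=\partial f$ is $\{0,1\}$-valued and supported on $X$. Write $z=\partial\Phi$ by Lemma 7, and replace each signed member of $\Phi$ by its split. The signs of the near points with root face $e$ sum to $z(e)$. Pair them with opposite signs, leaving one positive point if $z(e)=1$. That point was placed, since $e\in X$.

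Replace each pair by its round-3 exchange. For every temporary point $y$ that results, write $-y=-b+(b-y)$ and replace $b-y$ by its round-4 exchange. Each negative near point was paired at most once, so each anchor is used at most once.

We obtain $z=\partial(P-N')$, where $P$ is a sum of placed points and $N'\subseteq N$. Thus $P+N-N'$ is a nonnegative sum of placed level-$r$ points, and
$$\partial(P+N-N')=z+\partial N.\tag{6}$$
The right side is at most $1$, so this sum is a set.

To prove (A4), enlarge $S$ level by level. Suppose all flats of level below $r$ are covered exactly once, and only placed points of level below $r$ have been added. In a sheet of level $r$:

- unmarked faces are covered once;
- fresh faces of rounds 1–4 are uncovered;
- faces in $X$ are covered at most once.

For the last assertion, condition 3 ensures that a reserved flat has no placed point of lower level, and that any other exact flat has at most one.

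Hence $z=\partial(1/Q-\mathbf1_S-\mathbf1_N)$ is $\{0,1\}$-valued and supported on $X$. Adding the set from (6) covers every face of this sheet exactly once. It affects neither lower-level flats nor level-$r$ flats of other sheets. This proves (A4) and Proposition 8. ∎

## 6. Covering almost all unmarked flats

Call a point *open* if, after §5, it is unblocked and lies on no marked flat. By sparseness and (A2), all but $o(Q)$ points of each unmarked exact flat are open.

**Lemma 9.** *There is a function $w$, equal to $(1+o(1))/Q$ on open points and zero elsewhere, such that $w(E):=\sum_{p\in E}w(p)=1$ for every unmarked exact flat $E$.*

*Proof.* For a function $f$ on a sheet, let $f_J$ be its average over the coordinates outside $J$. Put
$$Rf=\sum_{|I|\le s}\ \sum_{J\subseteq I}(-1)^{|I\setminus J|}f_J.$$
The same sum over all $I$ equals $f$, and the inner sum has zero average in each coordinate of $I$. Therefore
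$$\partial Rf=\partial f,\qquad \|Rf\|_\infty\le3^r\|\partial f\|_\infty/Q.$$

Start with $w=1/Q$ on open points, and treat the levels in increasing order. In a sheet of level $r$, put $f=1/Q-\mathbf1_T-w$. The error $\partial f$ vanishes on marked faces and lower-level faces, and is $o(1)$ elsewhere.

Add to $w$ the restriction of $Rf$ to the open points of level $r$. Marked and lower-level faces are unaffected. On any other face, the restriction omits $O_D(\varepsilon Q)$ points. So the new error is at most
$$O_D(\varepsilon)\,3^r\|\partial f\|_\infty\le\tfrac12\|\partial f\|_\infty.$$
Iterating removes the error and changes each weight by $o(1/Q)$ in total. ∎

By (T4), heavy tracks have $w(F)\le1-\varepsilon/3$. Light tracks have $w(F)\le u(F)\le1/10$. Put $\gamma=n^{-c}$.

**Proposition 10.** *Whp we can legally place further open points, at most one on each exact flat, so that:*

1. *the unmarked exact flats left uncovered form an $O(\gamma)$-sparse family;*
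2. *each $B_E$ retains at least $2\gamma^{1/2}Q$ unblocked points.*

*The points are placed singly. Each point receives intensity at most $M/(2Q)$, and each long light track at most $4u(F)$.*

*Proof.* For an exact flat, put $m_E=0$ if it is marked or already covered, and $m_E=1$ otherwise. Define
$$P_m(x)=\sum_{i=0}^m\frac{(-x)^i}{i!},\qquad P_{-1}=0,\qquad g_m=\frac{P_{m-1}}{P_m}.$$
Since $P_m'=-P_{m-1}$,
$$g_m'=g_m(g_m-g_{m-1})\qquad(m\ge1).\tag{7}$$

At time $\tau\in[0,1-\gamma]$, give a long track the factor $g_F=g_{m_F}(\tau w(F))$. Give a short track or knot the factor $g_F=\mathbf1[m_F\ge1]$. Place each point $p$ at rate
$$\lambda(p)=w(p)\prod_{F\ni p}g_F.$$
A full track has factor zero, so all capacities are respected. At time $0$, all nonzero factors equal $1$.

For a long track with $m=m_F\ge1$, put $\Delta_F=(g_m-g_{m-1})(\tau w(F))$. Then:

- for exact flats, $g_F=\Delta_F=1/(1-\tau)$;
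- for heavy tracks, $g_F=\Delta_F\le3/\varepsilon$;
- for light tracks, $1/2\le g_F\le2$, $g_F=1+O(u(F)^m)$ and $\Delta_F=O(u(F)^{m-1})$.

While (3) holds, any product of non-exact factors at an untied point is at most $n^{o(1)}$. Any product of factors at such a point is at most $\Gamma=n^{Cc}$, where $C$ is independent of $c$. In particular, $\lambda(p)\le2\Gamma/Q$.

**Tracked quantities.** We track polynomially many sums
$$Y=\sum_{p\in E}b(p)\Pi_p,\qquad \Pi_p=\prod_{F\in\mathcal J_p}g_F,$$
where $E$ is a long track and $\mathcal J_p$ is a family of tracks through $p$ that excludes $E$. There are three types.

(a) Take $b=w$, and let $\mathcal J_p$ contain all tracks through $p$ except $E$. Call this sum $A_E$. Then $A_E(0)=w(E)$, and $E$ is hit at rate $g_EA_E$.

(b) For exact $E$, take $b=1/Q$ on $B_E$ and zero elsewhere. Let $\mathcal J_p$ contain all non-exact tracks through $p$.

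(c) Fix an exact direction. If $p$ lies on an unmarked exact flat $E'\ne E$ of this direction, take $b(p)=1/Q$ and $\mathcal J_p=\{E'\}$. Omit all other points.

Put
$$\eta(\tau)=\max_Y\frac{|Y(\tau)-Y(0)|}{u(E)}.$$
Stop if $\eta>n^{-\theta/4}$ or (3) fails. Until then, $Y\le3u(E)$, and the claimed intensity bounds hold for small $c$. So (H) holds, and whp (3) does not fail.

In types (a) and (b), a tied point has $\Pi_p=0$ permanently. In type (c), $\Pi_p$ is a single exact factor. We may therefore use (3) wherever light tracks affect a nonzero $\Pi_p$.

**Drift.** Suppose $\Pi_p\ne0$, and let $F\in\mathcal J_p$ be long. By (7), the continuous change of $g_F$ contributes $\Pi_p\Delta_Fw(F)$ to the drift of $\Pi_p$. A hit on $F$ alone changes $\Pi_p$ by $-\Pi_p\Delta_F/g_F$, and $F$ is hit at rate $g_FA_F$. These contributions sum to
$$\Pi_p\Delta_F\,(w(F)-A_F).$$

We must correct for placed points that lie in two long tracks of $\mathcal J_p$, or in one of its knots or critical short tracks. By (T1), (T3) and (3), their total rate, counted with multiplicity, is
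$$O\big(\Gamma(n^{1/15-1}+n^{\theta/2}n^{-\theta})\big)=O(\Gamma n^{-\theta/2}).$$
Each counted event causes an error $O(\Gamma)$. Indeed, by (T2), a jump either kills $\Pi_p$ or changes at most one light factor, by a bounded ratio.

Since $|w(F)-A_F|\le\eta u(F)$, the drift of $Y/u(E)$ has absolute value
$$O\Big(\frac1{1-\tau}+(\log n)^{1-1/(d+2)}\Big)\eta(\tau)+O(\Gamma^2n^{-\theta/2}).\tag{8}$$

**Fluctuations.** A placed point lies in $O(n^{1/15})$ critical tracks. Each of these other than $E$ meets $E$ in $O(Q/n)$ points. So $Y$ has jumps $O(\Gamma n^{1/15-1})$.

Each nonzero $\Pi_p$ jumps at rate $O(\Gamma n^{1/15})$, by $O(\Gamma)$ each time. The predictable quadratic variation of $Y$ is therefore $O(\Gamma^3n^{2/15-1})$. For small $c$, both this and the jump bound are at most $n^{-3/4}$. Freedman's inequality shows that whp the martingale part of every $Y$ stays within $n^{-1/4}$ of zero.

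Since $u(E)\ge n^{-\theta}$, (8) and Gronwall's inequality give
$$\eta(\tau)\le n^{-\theta/2+O(c)+o(1)}<n^{-\theta/4}$$
up to and including the stopping time. Thus whp the process reaches time $1-\gamma$.

At that time, each uncovered unmarked exact flat has factor $1/\gamma$. The sums of type (c) give assertion 1.

By (A2), each sum of type (b) is at least $n^{-c/4}-n^{-\theta/4}$. Its terms are at most $n^{o(1)}/Q$ and vanish on blocked points. This gives assertion 2. ∎

## 7. Proof of Theorem 2

Apply Propositions 8 and 10. Then process the remaining uncovered unmarked exact flats in any order. For each such $E$, place a uniformly random point of $B_E$ that is unblocked and lies on no reserved flat already used in this final stage. Stop if there are fewer than $\gamma^{1/2}Q$ choices.

Until then, each point receives intensity $O(\gamma^{-1/2}/Q)$. The flats being processed form an $O(\gamma)$-sparse family. So every long non-exact track and every reserved flat receives intensity $O(\gamma^{1/2})u(F)$. In particular, (H) holds throughout all three stages.

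Let $B$ be the unblocked part of some $B_E$ at the start of this stage. By Lemma 3(b), only $o(|B|)$ of its points become blocked. The number of its points lying on used reserved flats has compensator $O(\gamma^{1/2})|B|$ and jumps $O(Q/n)$. By (1), this is also $o(|B|)$. Since $|B|\ge2\gamma^{1/2}Q$, whp the stage does not stop early.

The points placed in §6 and in this stage satisfy the hypothesis of (A4). We obtain a set $S$ of placed points with exactly one point on every exact flat. It also respects the capacity of every non-exact track.

Unit vectors are moves, so each set $\{x\}\times[n]^t$ is an exact flat. Thus $S$ is the graph of a colouring of $[n]^d$.

If $L$ has height at most $H$, each nonempty set $(L\cap[n]^d)\times\{z\}$ is a heavy track or lies in an exact flat. Hence $L$ is rainbow.

The grid points of any $t$-flat lie in a $t$-flat spanned by grid points. It therefore remains to bound $|S\cap F|$ for the light sets $F$ of §2. Every light track contains at most $d+1$ placed points. For $t=1$, all light sets are tracks, which proves the theorem with $\kappa=d+1$.

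For $t\ge2$, there are at most $n^{d(t+1)+t}$ short sets. By (H), each is hit with intensity at most $Mn^{-\theta}\le n^{-\theta/2}$. Put
$$j=\left\lceil\frac{2(d(t+1)+t+1)}{\theta}\right\rceil.$$
By (2), with probability $1-o(1)$ no short set is hit by $j$ batches. A batch has at most $6q^D$ points, so we may take $\kappa=6q^Dj$. This depends only on $d$ and $t$, and not on $K$ or $H$. ∎
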